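\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\Cz}{\mathbb C}
\newcommand{\Fz}{\mathbb F}
\newcommand{\Rz}{\mathbb R}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Nica amenability without nuclearity]{Semigroup C*-algebras: Nica amenability without nuclearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a quasi-lattice ordered group whose full and reduced semigroup C*-algebras coincide but are not nuclear. The algebra in question is simple, purely infinite and not even exact. This answers a question of X.~Li which goes back to M.~Laca and I.~Raeburn. It also yields a minimal non-amenable action of a finitely generated group on a locally compact space whose full and reduced crossed products agree. Moreover, we find semigroups with nuclear C*-algebras which do not embed into any exact group.
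\end{abstract}

\maketitle
\setlength{\parindent}{0pt}\setlength{\parskip}{0.25cm}

\section{Introduction}

For a discrete group, the full C*-algebra is nuclear precisely when the left regular representation is faithful on it. For semigroups, the two properties have separate histories. A.~Nica \cite{Ni} attached a full C*-algebra to every quasi-lattice ordered group $(G,P)$ and called the pair amenable if the left regular representation $\lambda: C^*_s(P)\to C^*_r(P)$ is faithful. M.~Laca and I.~Raeburn \cite{LR} developed methods for verifying this condition, and raised the possibility that it implies nuclearity.

X.~Li proved the opposite implication. By \cite[Theorem~6.1]{Li2}, if $P\subseteq G$ satisfies the independence and Toeplitz conditions, then nuclearity of $C^*_s(P)$ is equivalent to nuclearity of $C^*_r(P)$, to amenability of a canonical $G$-action, and to faithfulness of the regular representation with arbitrary coefficients. He asked in \cite[\S~9]{Li2} whether faithfulness of $\lambda$ alone can be added to this list. His theorem was later freed from its hypotheses, with a suitable definition of the full algebra (\cite[Theorem~5.6.44]{CELY}, \cite[Theorem~4.9]{LS}). The best result on his question is due to A.~Buss, D.~Ferraro and C.~Sehnem \cite{BFS}: the answer is positive if $P$ embeds into an exact group. The general case is recorded as open in the recent paper \cite{DL}.

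Behind the question lies the weak containment problem, which asks whether an action is amenable once its full and reduced crossed products agree. This is true for actions of exact discrete groups on locally compact spaces (\cite{Ma}, \cite{BEW}), and for \'etale groupoids which are strongly amenable at infinity \cite{Kr}. It has just been proved for all coarse groupoids of bounded geometry spaces as well (\cite{DT}, \cite{FLZ}). For general \'etale groupoids it is false, by examples of R.~Willett \cite{Wi} and of V.~Alekseev and M.~Finn-Sell \cite{AF}. However, these examples do not come from actions of groups (see \cite{BK}), so they say nothing about subsemigroups of groups.

Our main result is that the answer to Li's question is negative, already in Nica's original setting. \emph{There is a quasi-lattice ordered group $(G,P)$ such that $\lambda: C^*_s(P)\to C^*_r(P)$ is an isomorphism, while this C*-algebra is simple, purely infinite and not exact} (Theorem~\ref{main}). Thus the coefficients in \cite[Theorem~6.1]{Li2} and the exactness assumption in \cite{BFS} are both indispensable. As a consequence, \emph{the weak containment problem has a negative solution for minimal actions of finitely generated groups on locally compact spaces} (Corollary~\ref{action}).

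A second question in \cite[\S~9]{Li2} concerns the relation between nuclearity of $C^*_s(P)$ and exactness of the ambient group. A.~Dor-On and B.~Li \cite{DL} found a subsemigroup of a group which has a nuclear C*-algebra and embeds into no amenable group. We obtain one which embeds into no exact group (Theorem~\ref{ambient}).

Let us explain the construction. As in \cite{Wi}, the non-amenable part of our groupoid comes from a free group, and its representations are approximated by amenable parts. To place such a configuration inside a group, we use graphical small cancellation, following M.~Gromov \cite{Gro} and D.~Osajda \cite{Os}. The difficulty is that small cancellation forces the labelling of the graphs to be far from periodic, and then the space of limits of the graphs carries many new representations. All of them have to be approximated. We therefore take our labelling from a linear cellular automaton rather than from a random choice. The labels along a geodesic then determine a point of a compact group $T$. Representations which are absolutely continuous with respect to the Haar measure of $T$ can be approximated on periodic points. The singular representations are controlled by deleting subsets of $T$ of small measure.

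After the preliminaries in \S~\ref{prelim}, we prove these two estimates in \S~\ref{free}. The group is constructed in \S~\ref{group}, and \S~\ref{wc} shows that it has an action with weak containment and non-exact crossed product. In \S~\ref{semigroups}, which does not depend on \S\S~\ref{free}--\ref{wc}, we turn actions of this kind into quasi-lattice orders. The main results are deduced in \S~\ref{nuc}, and \S~\ref{future} lists what remains open.

\section{Preliminaries}\label{prelim}

\subsection{The setting}\label{setting}

Groups are countable and discrete, with unit $e$. Locally compact spaces are Hausdorff and second countable. The set $2^G$ of subsets of a group $G$ carries the product topology and the action by left translations.

Let $P\subseteq G$ be a subsemigroup containing $e$, and write $g\le h$ if $g^{-1}h\in P$. The pair $(G,P)$ is \emph{quasi-lattice ordered} if $P\cap P^{-1}=\{e\}$ and every non-empty set $P\cap gP$, $g\in G$, is of the form $pP$ with $p\in P$. In this case $C^*_s(P)$ is Nica's universal C*-algebra \cite{Li1}, and the independence and Toeplitz conditions hold \cite[\S~8.1]{Li2}. By \cite[Corollary~2.9 and Lemma~4.2]{Li2}, the $G$-space of \cite{Li2} is
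\[
\Omega_P^G=\{\chi\in 2^G:\ \chi\neq\emptyset,\ \chi P^{-1}\subseteq\chi,\ \chi\text{ is upward directed}\}.
\]
We use two results from \cite{Li2}. First, $C^*_s(P)$ and $C^*_r(P)$ are full corners in the full and reduced crossed products of $C_0(\Omega_P^G)$ by $G$, and $\lambda$ is the restriction of the regular representation (Theorem~5.24). Second, these algebras are nuclear if and only if $G$ acts amenably on $\Omega_P^G$ (Theorem~6.1).

\subsection{Tempered representations}

Let a group $\Gamma$ act on a locally compact space $X$. A representation of $C_0(X)\rtimes\Gamma$ is \emph{tempered} if it factors through $C_0(X)\rtimes_r\Gamma$. The action has \emph{weak containment} if all representations are tempered.

A covariant representation $(\pi,u)$ extends to the bounded Borel functions on $X$. We say that it is \emph{concentrated} on an invariant Borel set $Y$ if $\pi(1_Y)=1$. Every representation is the direct sum of one concentrated on $Y$ and one concentrated on $X\setminus Y$. We call $Y$ \emph{Borel amenable} if there are Borel maps $m_n:Y\to\operatorname{Prob}(\Gamma)$ with $\norm{g\,m_n(y)-m_n(gy)}_1\to0$ for all $g\in\Gamma$ and $y\in Y$. This property passes to invariant Borel subsets and to finite unions.

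\begin{lemma}\label{borel}
A representation concentrated on a Borel amenable set is tempered. An invariant Borel set $Y$ is Borel amenable in each of the following cases.
\begin{itemize}
\item[(a)] There is an equivariant Borel map from $Y$ to a countable $\Gamma$-set with amenable stabilizers.
\item[(b)] There is a Borel map assigning to each $y\in Y$ a sequence $(g_i(y))_{i\ge0}$ of distinct elements of $\Gamma$, such that $(g\,g_i(y))_i$ and $(g_i(gy))_i$ have a common tail for all $g$ and $y$.
\end{itemize}
\end{lemma}

\begin{proof}
Define isometries $J_n\xi=\sum_g\pi(m_n(\cdot)(g)^{1/2})\xi\otimes\delta_g$, and let $\lambda^\Gamma$ be the left regular representation of $\Gamma$. Then
\[
J_n^*(\pi(f)u_s\otimes\lambda^\Gamma_s)J_n=\pi(fc_{n,s})u_s,\qquad c_{n,s}(y)=\sum_g m_n(y)(g)^{1/2}\,m_n(s^{-1}y)(s^{-1}g)^{1/2}.
\]
As $c_{n,s}\to1$ pointwise and boundedly on $Y$, the pair $(\pi,u)$ is weakly contained in $(\pi\otimes1,u\otimes\lambda^\Gamma)$. The latter is tempered by Fell's absorption principle.

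For (a), it suffices to treat an orbit $\Gamma/\Lambda$. Choose coset representatives $g_c$ and asymptotically invariant $\mu_n\in\operatorname{Prob}(\Lambda)$, and set $m_n(c)=g_c\mu_n$. For (b), take the uniform measure on $g_0(y),\dots,g_n(y)$.
\end{proof}

\subsection{Families of finite subsets}\label{families}

\begin{definition}
A \emph{complex} on a group $\Gamma$ is a non-empty family $\cK$ of non-empty finite subsets of $\Gamma$ which is closed under left translations and under passing to non-empty subsets. It is \emph{free} if $\Gamma$ acts freely on $\cK$. We let $\Omega_\cK\subseteq2^\Gamma$ be the locally compact $\Gamma$-space of non-empty sets all of whose non-empty finite subsets lie in $\cK$.
\end{definition}

The compact open set $\{\omega\in\Omega_\cK:e\in\omega\}$ meets every orbit. The reduction of the transformation groupoid to this set is
\[
\cG_\cK=\{(\omega,g):\ e,g\in\omega\},\qquad(\omega,g)(g^{-1}\omega,h)=(\omega,gh).
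\]
Its full and reduced C*-algebras are full corners in the corresponding crossed products (\cite{MRW}; compare \cite[Corollary~5.23]{Li2}). So temperedness can be tested on this corner.

For $e,g\in\sigma\in\cK$, let $d_{\sigma,g}$ be the characteristic function of $\{(\omega,g):\sigma\subseteq\omega\}$. These functions span a dense subspace of $C^*(\cG_\cK)$. The reduced norm is $\norm d_r=\sup_{\omega\in\Omega_\cK}\norm{\lambda_\omega(d)}$, where $\lambda_\omega$ is the regular representation on $\ell^2(\omega)$. The matrix $\lambda_\omega(d_{\sigma,g})$ has entry $1$ at $(h,h')$ if
\begin{equation}\label{entries}
h'=hg\quad\text{and}\quad h\sigma\subseteq\omega,
\end{equation}
and entry $0$ otherwise.

\section{An action of the free group}\label{free}

\subsection{Expansiveness along geodesics}

Let $F$ be the free group on $a,b$, and put $S=\{a^{\pm1},b^{\pm1}\}$. Let $T$ be the compact group of sequences $x=(x_0,x_1,\dots)$ of row vectors $x_j\in\Fz_3^2$, with Haar measure $\nu$. The group $GL_2(\Fz_3[t])$ acts on $T$ from the right by automorphisms, with $t$ acting as the shift. Thus $(xA)_j=x_jA_0+x_{j+1}A_1$ for $A=A_0+tA_1$. We let $a$ act as $\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$, whose inverse is $\left(\begin{smallmatrix}0&1\\-1&t\end{smallmatrix}\right)$. We let $b$ act as the conjugate of this matrix by $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$.

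The measure $\nu$ and the finite sets $T_n$ of $n$-periodic sequences are $F$-invariant. For every clopen $K\subseteq T$ we have $|K\cap T_n|=\nu(K)|T_n|$ once $n$ is large.

\begin{lemma}\label{expansive}
Let $f_{-L},\dots,f_L$ be the vertices of a reduced path in the Cayley tree of $F$, with $f_0=e$ and $L\ge1$. If $x,x'\in T$ satisfy $(xf_i)_0=(x'f_i)_0$ for all $i$, then $x_j=x'_j$ for $0\le j\le L$.
\end{lemma}

\begin{proof}
For $0\ne v\in T$, let $o(v)$ be the least $j$ with $v_j\ne0$. The four matrices $A_1$ belonging to $a,a^{-1},b,b^{-1}$ annihilate precisely the four distinct lines spanned by $(0,1)$, $(1,0)$, $(1,-1)$, $(1,1)$. Hence, if $o(v)\ge1$, then $o(vs)=o(v)-1$ for all $s\in S$ with at most one exception.

Suppose that $v=x-x'\neq0$. By assumption, $o(vf_i)\ge1$ for all $i$. As $f_1\ne f_{-1}$, we may assume that $o(vf_1)=o(v)-1$. Whenever $o(vf_i)=o(vf_{i-1})-1$, the exceptional letter for $vf_i$ is the one leading back to $f_{i-1}$, so that $o$ drops again in the next step. Therefore $o(v)=o(vf_L)+L\ge L+1$.
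\end{proof}

\subsection{Two norm estimates}

Let $F$ act on $Z=T\times2^F$ by $(x,\eta)f=(xf,f^{-1}\eta)$. Let $B=C(Z)\rtimes F$ be the full crossed product, viewed as a completion of $C_c(Z\times F)$. A representation of $B$ is \emph{$\nu$-normal} if the spectral measure of its restriction to $C(T)$ is absolutely continuous with respect to $\nu$. Let $\norm\beta_\nu$ be the supremum of $\norm{\pi(\beta)}$ over all $\nu$-normal representations $\pi$.

A \emph{model of period $n$} is a finite right $F$-set $M$ with an equivariant map $p:M\to T_n\times2^F$. It gives a representation of $B$ on $\ell^2(M)$ by
\begin{equation}\label{model}
(\pi_M(\beta)\xi)(y)=\sum_{f\in F}\beta(p(y),f)\,\xi(yf).
\end{equation}
Let $\norm\beta_n$ be the supremum of $\norm{\pi_M(\beta)}$ over all models of period $n$.

The next lemma is a relative version of the fact that finite permutation representations determine the norm of $C^*(F)$ \cite{LuS}. Its proof combines ideas from \cite{Ch}, \cite{LuS} and \cite{Ke}.

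\begin{lemma}\label{periodic}
For every $\beta\in C_c(Z\times F)$ we have $\norm\beta_\nu\le\liminf_n\norm\beta_n$.
\end{lemma}

\begin{proof}
Let $\pi$ be $\nu$-normal. We replace $\pi$ three times by representations which weakly contain it. Throughout, we use that if representations $\pi_k$ converge strongly to $\pi$ on $C(Z)$ and on the unitaries $u_a,u_b$, then $\pi_k(\beta)\to\pi(\beta)$ strongly.

\emph{Step 1.} We may assume that $\pi$ acts on a separable space and has infinite multiplicity. Then it is realized on $L^2(Z,\mu;\ell^2)$, where $\mu$ is a quasi-invariant probability measure whose marginal on $T$ is absolutely continuous with respect to $\nu$. Here $C(Z)$ acts by multiplication, and
\[
(u_s\xi)(z)=r_s(z)^{1/2}c_s(z)\xi(zs)\qquad(s=a,b),
\]
where $r_s$ is the Radon--Nikodym derivative and $c_s:Z\to U(\ell^2)$ is Borel. Since $F$ is free, every pair of Borel maps $c_a,c_b$ defines a representation. We can approximate $c_s$ pointwise in the strong topology by Borel maps into $U(k)\subseteq U(\ell^2)$, $k\to\infty$. The resulting representations preserve the subspaces $L^2(Z,\mu;\Cz^k)$, which increase and have dense union. So we may assume that $\pi$ acts on $L^2(Z,\mu;\Cz^k)$, with $c_s(z)\in U(k)$.

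\emph{Step 2.} Equip $X=Z\times U(k)\times\Rz$ with the product of $\mu$, the Haar measure and $\exp(-\theta)\,d\theta$. The Maharam extension
\[
(z,v,\theta)s=(zs,\ vc_s(z),\ \theta+\log r_s(z))\qquad(s=a,b)
\]
is a measure preserving action of $F$. Let $\kappa$ be the representation of $B$ on $L^2(X)$ given by formula \eqref{model}, with $p$ the projection onto $Z$. The isometries $J_N:L^2(Z,\mu;\Cz^k)\to L^2(X;\Cz^k)$,
\[
(J_N\xi)(z,v,\theta)=(2N)^{-1/2}\,1_{[-N,N]}(\theta)\exp(\theta/2)\,v\,\xi(z),
\]
intertwine the actions of $C(Z)$. By dominated convergence, $\norm{\kappa(u_s)J_N\xi-J_Nu_s\xi}\to0$ as $N\to\infty$. Hence $\norm{\pi(\beta)}\le\norm{\kappa(\beta)}$.

\emph{Step 3.} Add to $X$ a disjoint copy of $T\times\Rz$, with $F$ acting on the first factor, and map this copy to $T\times\{\emptyset\}\subseteq Z$. This can only increase $\norm{\kappa(\beta)}$. Now $X$ disintegrates over $(T,\nu)$ into $\sigma$-finite measures which are infinite and non-atomic. By Rokhlin's skew product theorem, we may identify $X$ with $T\times\Rz$, equipped with the product of $\nu$ and Lebesgue measure, in such a way that
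\[
(x,y)s=(xs,\alpha_s(x)y)\qquad(s=a,b)
\]
for measurable maps $\alpha_s$ from $T$ to the group of measure preserving transformations of $\Rz$. The map $X\to2^F$ has the form $w\mapsto\{f:wf\in E\}$ for a measurable set $E\subseteq X$. Conversely, every triple $(\alpha_a,\alpha_b,E)$ defines a representation of $B$. This representation varies strongly continuously when the $\alpha_s$ converge in measure and $1_E$ converges locally in measure.

Let $D_j$ be the set of dyadic intervals of length $2^{-j}$ in $[-j,j)$. The groups of permutations of $D_j$ increase with $j$, and their union is weakly dense in the group of measure preserving transformations. So we may assume that, for some $j$, the $\alpha_s$ are locally constant maps into the permutation group of $D_j$, and $E$ corresponds to a clopen subset of $T\times D_j$. The same then holds for all larger $j$.

Now $T\times D_j$ is a compact $F$-space with a continuous equivariant map to $Z$, and $T_n\times D_j$ is a model of period $n$. For $\xi\in C(T\times D_j)$, the function $\kappa(\beta)\xi$ is continuous, and its restriction to this model is given by \eqref{model}. Since the sets $T_n$ equidistribute, $\norm{\kappa(\beta)\xi}\le\liminf_n\norm\beta_n\norm\xi$. As $j$ grows, these vectors $\xi$ are dense in $L^2(X)$.
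\end{proof}

The second estimate uses the minimax argument of J.~Rainwater \cite{Ra}.

\begin{lemma}\label{delete}
For $\beta\in B$ and $\varepsilon>0$, there is a clopen set $K\subseteq T$ with $\nu(K)\ge1-\varepsilon$ and $\norm{\beta1_K}\le\norm\beta_\nu+\varepsilon$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the compact convex set of states $\varphi$ on $B$ with $\varphi(\beta^*\beta)\ge(\norm\beta_\nu+\varepsilon)^2$. If $\mathcal C$ is empty, take $K=T$. Otherwise put $\delta=\varepsilon^2/\norm\beta^2$.

Since $\nu$ is invariant, the Lebesgue decomposition for $C(T)$ splits every representation of $B$ into a $\nu$-normal and a singular subrepresentation. If $\varphi_{\rm sing}$ is the singular part of a state $\varphi$, we get
\[
\varphi(\beta^*\beta)\le\norm\beta_\nu^2+\norm\beta^2\varphi_{\rm sing}(1).
\]
So $\varphi_{\rm sing}(1)\ge\delta$ for $\varphi\in\mathcal C$. Hence, for each $\varphi\in\mathcal C$, the convex set
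\[
\mathcal D=\Big\{h\in C(T):\ 0\le h\le1,\ \int h\,d\nu\le\varepsilon\delta/6\Big\}
\]
contains a function $h$ with $\varphi(h)\ge\delta/2$. By the minimax theorem, there is a single $h\in\mathcal D$ with $\varphi(h)\ge\delta/3$ for all $\varphi\in\mathcal C$. Choose a clopen set $K$ with $\{h\le\delta/6\}\subseteq K\subseteq\{h<\delta/3\}$. Then $\nu(T\setminus K)\le\varepsilon$, and no state with $\varphi(1_K)=1$ lies in $\mathcal C$. This gives the norm estimate.
\end{proof}

\section{A small cancellation group}\label{group}

\subsection{The graphs}

For $\tau\subseteq F$, let $\hull(\tau)$ be the smallest subtree of the Cayley tree containing $\tau$. A \emph{symbol} is a triple $(U,\tau,f)$, where $U\subseteq T$ is clopen, $\tau\subseteq F$ is finite and $e,f\in\tau$. For clopen $K\subseteq T$, let $(U,\tau,f)^K\in C_c(Z\times F)$ be the characteristic function of
\[
\{((x,\eta),f):\ x\in U,\ \tau\subseteq\eta,\ x\cdot\hull(\tau)\subseteq K\}.
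\]
We extend this notation linearly. Let $\beta_1,\beta_2,\dots$ be an enumeration of the formal linear combinations of symbols with coefficients in $\mathbb Q(\sqrt{-1})$.

We construct clopen sets $T=K_1\supseteq K_2\supseteq\cdots$. Suppose that $K_m$ is given. By Lemma~\ref{periodic}, taking a disjoint union of $m$ models, we find $n_m$ and a model $M_m$ of period $n_m$ such that $|K_m\cap T_{n_m}|=\nu(K_m)|T_{n_m}|$ and
\begin{equation}\label{est1}
\norm{\beta_i^{K_m}}_\nu\le\norm{\pi_{M_m}(\beta_i^{K_m})}+1/m\qquad(i\le m).
\end{equation}
By Lemma~\ref{delete}, and since the finite set $T_{n_m}$ is $\nu$-null, there is a clopen set $K_{m+1}\subseteq K_m\setminus T_{n_m}$ with $\nu(K_m\setminus K_{m+1})\le2^{-m}/50$ and
\begin{equation}\label{est2}
\norm{\beta_i^{K_m}1_{K_{m+1}}}\le\norm{\beta_i^{K_m}}_\nu+1/m\qquad(i\le m).
\end{equation}
Note that $\nu(K_m)\ge49/50$ for all $m$.

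The finite sets $V_m=K_m\cap T_{n_m}$ are pairwise disjoint. Their union $V$ is contained in $V_1\cup\dots\cup V_m\cup K_{m+1}$, so every point of $V_m$ is isolated in $V$. Choose $L_m\ge m$ such that
\begin{equation}\label{isolated}
x\in V_m,\ x'\in V,\ x_j=x_j'\text{ for }0\le j\le L_m\quad\Longrightarrow\quad x=x'.
\end{equation}
Next choose a normal subgroup $N_m$ of finite index in $F$ which acts trivially on $T_{n_m}$ and $M_m$, and has no non-trivial element of length at most $12L_m$. Set $Q_m=F/[N_m,N_m]$. This group is virtually abelian, hence amenable.

It is classical that $Q_m$ is torsion-free. Indeed, suppose that $f\in F$ has finite order in $Q_m$. Then $f$ is trivial in the torsion-free abelianization of the free group $\langle f,N_m\rangle$, so it lies in $N_m$. As $N_m/[N_m,N_m]$ is torsion-free, $f\in[N_m,N_m]$.

\begin{definition}
Let $\Theta_m$ be the labelled graph with vertex set $V_m\times Q_m$ which has, for $s\in\{a,b\}$ and $x,xs\in V_m$, an edge from $(x,q)$ to $(xs,qs)$ with label $(x_0,s,(xs)_0)$. Let $\Theta$ be the disjoint union of the $\Theta_m$. Let $\Gamma$ be the group generated by the finitely many labels occurring in $\Theta$, with the labels of simple closed paths as defining relations.
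\end{definition}

The middle letters along a reduced path in $\Theta$ spell a reduced word in $F$. Hence the labelling is reduced, meaning that reduced paths have freely reduced labels, and $\Theta_m$ has no cycle of length at most $12L_m$. Left multiplication by $Q_m$ gives label preserving automorphisms of $\Theta_m$, and thus of $\Theta$.

\begin{lemma}\label{pieces}
Suppose that two reduced paths of length $2L_m$ in $\Theta$ have the same label, and that one of them lies in $\Theta_m$. Then both lie in $\Theta_m$, and they are $Q_m$-translates of each other.
\end{lemma}

\begin{proof}
Let $(x,q)$ and $(x',q')$ be the midpoints. Lemma~\ref{expansive} and \eqref{isolated} give $x=x'$. So $q'q^{-1}$ carries one path to the other.
\end{proof}

\subsection{The relators}

A \emph{piece} is a labelled path with two occurrences in $\Theta$ which are not related by a label preserving automorphism. By Lemma~\ref{pieces}, a piece which is a subpath of a simple closed path $\gamma$ in $\Theta_m$ has length less than $2L_m<|\gamma|/6$. For a reduced labelling, the bound $|\gamma|/6$ is the graphical $Gr'(1/6)$-condition. We need only the following consequence of this condition \cite[Lemma~2.15]{GS}: \emph{every label preserving map from a component of $\Theta$ to the Cayley graph of $\Gamma$ is an isometric embedding with convex image.} We call these images \emph{relators}, and we say that they have \emph{level} $m$ if they come from $\Theta_m$.

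\begin{lemma}\label{relators}
\begin{itemize}
\item[(i)] Every $g\in\Gamma$ lies in only finitely many relators of a given level.
\item[(ii)] The intersection of two distinct relators is empty or a finite convex tree.
\item[(iii)] A relator of level $m$ is a finite tree, or else its stabilizer in $\Gamma$ embeds into $Q_m$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) holds because $Q_m$ has finitely many orbits on the vertices of $\Theta_m$. For the other parts, note that a label preserving map from a connected graph to $\Theta$ or to the Cayley graph is determined by the image of one vertex. Also, a connected subgraph of $\Theta_m$ without reduced paths of length $2L_m$ is a finite tree.

Let $R$ have level $m$. If another relator shares a reduced path of length $2L_m$ with $R$, then by Lemma~\ref{pieces} the two embeddings differ by an element of $Q_m$, so the relators are equal. As intersections of convex subgraphs are convex, (ii) follows. If $R$ contains a reduced path of length $2L_m$, then for the same reason every label preserving automorphism of the corresponding component is given by a unique element of $Q_m$. This proves (iii).
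\end{proof}

From now until the end of \S~\ref{wc}, let $\cK$ be the complex of non-empty finite subsets of $\Gamma$ which are contained in a relator.

\begin{lemma}\label{freecomplex}
The complex $\cK$ is free.
\end{lemma}

\begin{proof}
Let $h\sigma=\sigma\subseteq R$ with $\sigma\in\cK$ and $R$ a relator. Then $h$ has finite order. If $hR=R$ and $R$ is not a finite tree, then $h=e$ by Lemma~\ref{relators}(iii), since $Q_m$ is torsion-free. Otherwise $\sigma$ lies in the finite convex tree $R\cap hR$. The geodesics between points of $\sigma$ then form a finite $h$-invariant tree, so $h$ fixes a vertex or the midpoint of an edge. As $\Gamma$ acts freely on its labelled Cayley graph, $h=e$.
\end{proof}

\section{Weak containment}\label{wc}

\subsection{Stable sets}

We call $\sigma\in\cK$ \emph{stable} if it is contained in relators of arbitrarily large level. For such $\sigma$, let $\hull(\sigma)$ be the union of all geodesics between points of $\sigma$. It lies in every relator containing $\sigma$. As the girth of $\Theta_m$ tends to infinity, it is a finite convex tree.

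If $\{e,g\}$ is stable, let $\phi(g)\in F$ be the word spelled by the middle letters along the geodesic from $e$ to $g$. For stable $\sigma\ni e$, the map $\phi$ is an isomorphism of trees from $\hull(\sigma)$ onto $\hull(\phi(\sigma))$. Moreover, $\phi(g^{-1}h)=\phi(g)^{-1}\phi(h)$ for all $g,h\in\hull(\sigma)$.

Let $U_\sigma$ be the clopen set of those $x\in T$ for which every edge of $\hull(\sigma)$, starting at $h$ and labelled $(c,s,c')$, satisfies $(x\phi(h))_0=c$ and $(x\phi(h)s)_0=c'$. By the definition of $\Theta_m$, for $x\in T_{n_m}$ and $q\in Q_m$,
\begin{equation}\label{fit}
\begin{gathered}
\text{there is a label preserving map }\hull(\sigma)\to\Theta_m\text{ with }e\mapsto(x,q)\\
\Longleftrightarrow\quad x\in U_\sigma\ \text{ and }\ x\cdot\hull(\phi(\sigma))\subseteq K_m.
\end{gathered}
\end{equation}
In that case the map is $h\mapsto(x\phi(h),q\phi(h))$.

Let $d=\sum_kz_kd_{\sigma_k,g_k}$ be a finite sum with $z_k\in\mathbb Q(\sqrt{-1})$. Such elements are dense in $C^*(\cG_\cK)$. We fix this expression for $d$ and set
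\[
\hat d=\sum_{\sigma_k\text{ stable}}z_k\,(U_{\sigma_k},\phi(\sigma_k),\phi(g_k)).
\]
This is one of the $\beta_i$.

\begin{lemma}\label{lower}
For all large $m$ we have $\norm{\pi_{M_m}(\hat d^{K_m})}\le\norm d_r$.
\end{lemma}

\begin{proof}
Take $m$ so large that no relator of level $m$ contains a translate of a non-stable $\sigma_k$. Since $Q_m$ is amenable, $\pi_{M_m}$ is weakly contained in the representation which \eqref{model} defines on $\ell^2(M_m\times Q_m)$, for the diagonal action. The orbits of this action are the sets $\{(yq,q):q\in Q_m\}$ with $y\in M_m$. Fix $y$, identify its orbit with $Q_m$, and write $p(y)=(x,\eta)$. The set $\eta$ is $N_m$-invariant, so it is the preimage of a set $\bar\eta\subseteq Q_m$.

Let $\sigma$ be stable and $e,g\in\sigma$. By \eqref{fit}, the matrix of $(U_\sigma,\phi(\sigma),\phi(g))^{K_m}$ on $\ell^2(Q_m)$ has entry $1$ at $(q,q')$ precisely if $q'=q\phi(g)$, $q\phi(\sigma)\subseteq\bar\eta$, and $\hull(\sigma)$ maps to $\Theta_m$ with $e\mapsto(xq,q)$. The other entries vanish.

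The vertices $(xq,q)$ with $xq\in K_m$ form a union of components of $\Theta_m$. So the matrix of $\hat d^{K_m}$ is the direct sum of a zero matrix and of blocks indexed by these components. Identify one of the components with a relator $R$, and let $\omega\subseteq R$ consist of its vertices $(xq,q)$ with $q\in\bar\eta$. If $(xq,q)$ and $(xq',q')$ correspond to $h$ and $h'$, the three conditions above read
\[
h'=hg,\qquad h\sigma\subseteq\omega,\qquad h\cdot\hull(\sigma)\subseteq R.
\]
The third condition follows from the second because $R$ is convex. Comparing with \eqref{entries}, we see that the block is zero if $\omega=\emptyset$, and is $\lambda_\omega(d)\oplus0$ otherwise.
\end{proof}

\subsection{Decomposing the spectrum}

Suppose that $\omega\in\Omega_\cK$ is not contained in any relator. Then every non-empty finite $\sigma\subseteq\omega$ is stable. Otherwise, by Lemma~\ref{relators}(i), only finitely many relators would contain $\sigma$. Each of them misses a point of $\omega$, and adding these points to $\sigma$ would give a finite subset of $\omega$ outside $\cK$. Hence $\hull(\omega)=\bigcup_\sigma\hull(\sigma)$ is an infinite locally finite tree. Let $Y$ be the invariant Borel set of those $\omega$ which lie in no relator and whose hull has at least two ends.

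\begin{lemma}\label{rest}
The set $\Omega_\cK\setminus Y$ is Borel amenable.
\end{lemma}

\begin{proof}
We split it into three parts. The finite sets $\omega$ form a countable free $\Gamma$-set. An infinite subset of a relator determines this relator by Lemma~\ref{relators}(ii), and infinite relators have amenable stabilizers by Lemma~\ref{relators}(iii). So Lemma~\ref{borel}(a) applies to these two parts. For the remaining $\omega$, the tree $\hull(\omega)$ has exactly one end. Take the ray to this end which starts at the first element of $\omega$ in a fixed enumeration of $\Gamma$. Then Lemma~\ref{borel}(b) applies.
\end{proof}

\begin{lemma}\label{upper}
Every representation concentrated on $Y$ is tempered.
\end{lemma}

\begin{proof}
Let $Y_0=\{\omega\in Y:e\in\omega\}$, and let $\pi$ be the compression of the given representation to $C^*(\cG_\cK)$.

Fix $\omega\in Y_0$. For finite $\sigma$ with $e\in\sigma\subseteq\omega$ and for $m\ge1$, the compact set
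\[
\{x\in U_\sigma:\ x\cdot\hull(\phi(\sigma))\subseteq K_m\}
\]
is non-empty by \eqref{fit}, because $\sigma$ is stable. These sets decrease as $\sigma$ and $m$ increase, so they have a common point $x(\omega)$. In particular,
\begin{equation}\label{inK}
x(\omega)\cdot\hull(\phi(\omega))\subseteq\bigcap_mK_m.
\end{equation}
Since $\hull(\omega)$ contains a bi-infinite geodesic, Lemma~\ref{expansive}, applied at a vertex of this geodesic, shows that $x(\omega)$ is the only point of $\bigcap_\sigma U_\sigma$. Therefore $x(g^{-1}\omega)=x(\omega)\phi(g)$ for $g\in\omega$. Also, $\omega\mapsto x(\omega)$ has closed graph in $Y_0\times T$, so it is continuous.

Put $Z_0=\{(x,\eta)\in Z:e\in\eta\}$. The formula
\[
\Phi(\omega,g)=\big((x(\omega),\phi(\omega)),\phi(g)\big)
\]
defines a Borel homomorphism from $\cG_\cK|_{Y_0}$ to the reduction of $Z\rtimes F$ to $Z_0$. It preserves the word length of the group coordinate. It is bijective on range fibres, because $\phi$ maps $\omega$ bijectively onto $\phi(\omega)$. Hence $\beta\mapsto\beta\circ\Phi$ respects convolution and involution. It sends compactly supported continuous functions to bounded Borel functions involving only finitely many $g\in\Gamma$. Composing with the Borel extension of $\pi$, we obtain a representation of the full C*-algebra of the reduction, which is $1_{Z_0}B1_{Z_0}$. Thus $\norm{\pi(\beta\circ\Phi)}\le\norm\beta$.

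Now let $d$ be as above. We claim that for every $m$,
\begin{equation}\label{pullback}
d=(\hat d^{K_m}1_{K_{m+1}})\circ\Phi\quad\text{on }\cG_\cK|_{Y_0}.
\end{equation}
A term $d_{\sigma,g}$ with non-stable $\sigma$ vanishes on $\cG_\cK|_{Y_0}$. For stable $\sigma$, we have $\sigma\subseteq\omega$ if and only if $\phi(\sigma)\subseteq\phi(\omega)$ and $x(\omega)\in U_\sigma$. Indeed, suppose that the latter two conditions hold. Given $h\in\sigma$, choose $h'\in\omega$ with $\phi(h')=\phi(h)$. The labels of the geodesics from $e$ to $h$ and to $h'$ are both read off from $x(\omega)$ along the word $\phi(h)$, so $h=h'$. The other direction is clear. Finally, by \eqref{inK}, the conditions involving $K_m$ and $K_{m+1}$ hold automatically. This proves \eqref{pullback}.

Combining \eqref{pullback}, \eqref{est2}, \eqref{est1} and Lemma~\ref{lower}, we get for all large $m$
\[
\norm{\pi(d)}\le\norm{\hat d^{K_m}1_{K_{m+1}}}\le\norm{\hat d^{K_m}}_\nu+\frac1m\le\norm{\pi_{M_m}(\hat d^{K_m})}+\frac2m\le\norm d_r+\frac2m.\qedhere
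\]
\end{proof}

\subsection{Failure of exactness}

We adapt the argument of S.~Wassermann \cite{Wa}.

\begin{lemma}\label{nonexact}
The complex $\cK$ contains sets of every finite positive cardinality, and $A=C^*_r(\cG_\cK)$ is not exact.
\end{lemma}

\begin{proof}
For $s\in\{a,b\}$, at least $0.96\,|V_m|$ points $x\in V_m$ satisfy $xs\in V_m$, since $|V_m|\ge0.98\,|T_{n_m}|$. Choose a finite non-empty set $E\subseteq Q_m$ with $|E\cap Es|\ge0.98\,|E|$ for $s=a,b$. The subgraph of $\Theta_m$ induced on $V_m\times E$ has average degree at least $4\cdot0.96\cdot0.98>3.7$. So the same is true for its intersection with some component. This gives a set $\Delta_m\in\cK$, contained in a relator of level $m$, whose induced graph has average degree greater than $3.7$. This graph contains a cycle, so $|\Delta_m|\to\infty$.

For $s\in\{a,b\}$, put $w_s=\sum_\ell d_{\{e,\ell\},\ell}$, where $\ell$ runs over the labels with middle letter $s$, and put $w_{s^{-1}}=w_s^*$. Any three points of a set $\omega\in\Omega_\cK$ lie in a relator, and relators are convex. So $\lambda_\omega(w_s)$ is a partial permutation matrix, and $\norm{w_s}_r\le1$.

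Let $D=\prod_m\mathcal L(\ell^2(\Delta_m))$, and let $\tr$ be the limit of the normalized traces along a free ultrafilter. Set $I=\{z\in D:\tr(z^*z)=0\}$ and $\tilde w_s=(\lambda_{\Delta_m}(w_s))_m$. Consider the self-adjoint element
\[
y=\sum_{s\in S}w_s\otimes\tilde w_s\in A\otimes_{\min}D.
\]
The unit vectors $|\Delta_m|^{-1/2}\sum_{h\in\Delta_m}\delta_h\otimes\delta_h$ define states on $A\otimes_{\min}D$, where $A$ acts by $\lambda_{\Delta_m}$. The value of the $m$-th state at $y$ is the average degree of $\Delta_m$. Their limit $\psi$ along the ultrafilter satisfies $\psi(y)\ge3.7$ and $\psi(1\otimes z)=\tr(z)$, so $\psi$ vanishes on $A\otimes_{\min}I$. If $A$ were exact, the image $\bar y$ of $y$ in $A\otimes_{\min}(D/I)$ would therefore have norm at least $3.7$.

On the other hand, $\tr(\tilde w_{s_1}\cdots\tilde w_{s_{2k}})$ lies in $[0,1]$. It vanishes unless $s_1\cdots s_{2k}=e$ in $F$, since the girth of $\Theta_m$ tends to infinity. The adjacency operator of the $4$-regular tree has norm $2\sqrt3$, so there are at most $(2\sqrt3)^{2k}$ such words. As $\id\otimes\tr$ is a faithful conditional expectation on $A\otimes_{\min}(D/I)$, we conclude that
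\[
\norm{\bar y}=\lim_k\norm{(\id\otimes\tr)(\bar y^{2k})}^{1/2k}\le2\sqrt3<3.7.\qedhere
\]
\end{proof}

Lemmas~\ref{borel}, \ref{freecomplex}, \ref{rest}, \ref{upper} and \ref{nonexact} together prove the following.

\begin{theorem}\label{thm-action}
There are a finitely generated group $\Gamma$ and a free complex $\cK$ on $\Gamma$, containing sets of every finite positive cardinality, such that the action of $\Gamma$ on $\Omega_\cK$ has weak containment and $C_0(\Omega_\cK)\rtimes_r\Gamma$ is not exact.
\end{theorem}

\section{Semigroups associated with complexes}\label{semigroups}

In this section, $\cK$ is an arbitrary free complex on a group $\Gamma$. The semigroup we attach to it is an equivariant version of the interval monoids of P.~Dehornoy and F.~Wehrung \cite{DW}.

\subsection{The quasi-lattice order}

Let $G$ be the free product of $\Gamma$ with a free group of rank two. Let $O\subseteq\cK$ be a set of orbit representatives, and choose elements $t_o$, $o\in O$, which freely generate a subgroup of the second factor. For $\sigma=go$ with $g\in\Gamma$ and $o\in O$, put $t_\sigma=gt_o$. For $\sigma,\tau\in\cK$ we set
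\[
[\sigma,\tau]=t_\sigma^{-1}t_\tau.
\]
Then $[g\sigma,g\tau]=[\sigma,\tau]$ for $g\in\Gamma$, and $[\sigma,\tau][\tau,\rho]=[\sigma,\rho]$.

We call $[\sigma,\tau]$ a \emph{letter} if $\sigma\ne\tau$, and a \emph{positive letter} if $\sigma\subsetneq\tau$. A letter determines the pair $(\sigma,\tau)$ up to simultaneous translation by $\Gamma$. Two letters $[\sigma,\tau]$ and $[\sigma',\tau']$ are \emph{composable} if $\sigma'\in\Gamma\tau$. Their product is then a letter or $e$. A word in the letters is \emph{normal} if no two consecutive letters are composable.

When we write out a normal word using $[go,ho']=t_o^{-1}(g^{-1}h)t_{o'}$, no subword $t_o^{\pm1}t_o^{\mp1}$ occurs. By the normal form theorem for free products, every element of the subgroup generated by the letters is represented by a unique normal word. To multiply two normal words, one cancels inverse pairs at the junction and then merges at most one composable pair.

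\begin{definition}
Let $P=P(\cK)\subseteq G$ be the unital semigroup generated by the positive letters.
\end{definition}

The product of two composable positive letters is a positive letter. So $P$ consists of the normal words in positive letters, and $P\cap P^{-1}=\{e\}$. We also note:
\begin{equation}\label{prefix}
\begin{gathered}
\text{if }p\in P\text{ has normal form }h_1\cdots h_{n-1}[\sigma,\tau]\text{ and }p\le p',\text{ then the normal}\\
\text{form of }p'\text{ begins with }h_1\cdots h_{n-1}[\sigma,\tau']\text{ for some }\tau'\supseteq\tau.
\end{gathered}
\end{equation}

\begin{lemma}\label{qlo}
The pair $(G,P)$ is quasi-lattice ordered.
\end{lemma}

\begin{proof}
Let $g\in G$ be such that $I=P\cap g^{-1}P$ is non-empty. If $g\in P$, then $I=P$. Otherwise, as $g\in PP^{-1}$, it has a normal form $h_1\cdots h_n$. Let $h_i=[\sigma,\tau]$ be the first letter which is not positive.

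Take $q\in I$. The letter $h_i$ cannot survive unchanged in the normal form of $gq\in P$. So the normal form of $q$ begins with $h_n^{-1}\cdots h_{i+1}^{-1}[\tau,\rho]$, where either $\rho=\sigma$ or $[\sigma,\rho]$ is a letter of $gq$. In both cases $\sigma\cup\tau\subseteq\rho$. Hence $\sigma\cup\tau\in\cK$, the element
\[
q_0=h_n^{-1}\cdots h_{i+1}^{-1}[\tau,\sigma\cup\tau]
\]
lies in $P$, and $q\in q_0P$. Conversely, $gq_0=h_1\cdots h_{i-1}[\sigma,\sigma\cup\tau]\in P$. Thus $I=q_0P$.
\end{proof}

\subsection{The spectrum}

Let $\Omega^\infty_\cK$ be the set of infinite members of $\Omega_\cK$. Define
\[
j:\Omega_\cK\to\Omega_P^G,\qquad j(\omega)=\bigcup_{\sigma\in\cK,\ \sigma\subseteq\omega}t_\sigma P^{-1}.
\]

\begin{lemma}\label{embedding}
The map $j$ is a $\Gamma$-equivariant homeomorphism onto a closed subset. The sets $g\,j(\Omega_\cK^\infty)$, $g\Gamma\in G/\Gamma$, are pairwise disjoint.
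\end{lemma}

\begin{proof}
Equivariance is clear, and $j$ is injective since $t_\sigma\le t_\tau$ holds if and only if $\sigma\subseteq\tau$. Let $g\in G$ satisfy $g\le t_\rho$ for some $\rho\in\cK$, and take $\rho$ minimal with this property. By minimality, the normal form of $p=g^{-1}t_\rho$ does not end with a letter $[\rho',\rho]$. So for $\sigma\ne\rho$, the normal form of $g^{-1}t_\sigma$ is that of $p$ followed by $[\rho,\sigma]$. Hence $g\le t_\sigma$ if and only if $\rho\subseteq\sigma$. This shows that for every $g\in G$, the set $\{\omega:g\in j(\omega)\}$ is either empty or a compact open set $\{\omega:\rho\subseteq\omega\}$. So $j$ is continuous and proper.

Now suppose that $g\,j(\omega)=j(\omega')$ with $\omega,\omega'$ infinite. Then there are finite sets $\tau\subsetneq\tau'\subseteq\omega$ and $\sigma,\sigma'\subseteq\omega'$ with $t_\sigma\le gt_\tau\le gt_{\tau'}\le t_{\sigma'}$. By \eqref{prefix}, every element between $t_\sigma$ and $t_{\sigma'}$ has the form $t_\rho$. Write $gt_\tau=t_\rho$ and $gt_{\tau'}=t_{\rho'}$. Then $[\tau,\tau']=[\rho,\rho']$, so $\rho=h\tau$ for some $h\in\Gamma$. It follows that $g=h\in\Gamma$.
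\end{proof}

\begin{lemma}\label{ends}
The complement of $G\,j(\Omega_\cK^\infty)$ in $\Omega_P^G$ is Borel amenable.
\end{lemma}

\begin{proof}
The principal sets $gP^{-1}$ form a free orbit, to which Lemma~\ref{borel}(a) applies. Let $\chi$ be a non-principal point of the complement, and let $g\in\chi$. Choose $p_1\le p_2\le\cdots$ in $P$ such that the elements $gp_n$ are cofinal in $\chi$.

Suppose that the normal forms of the $p_n$ have bounded length. By \eqref{prefix}, for large $n$ we have $p_n=p[\sigma,\tau_n]$ with fixed $p,\sigma$ and increasing $\tau_n$. Then $\chi=gpt_\sigma^{-1}j(\bigcup_n\tau_n)$, so $\chi$ is principal or lies in $G\,j(\Omega^\infty_\cK)$. Both cases are excluded.

So the lengths are unbounded, and by \eqref{prefix} the normal forms converge to an infinite normal word $h_1h_2\cdots$. The product $h_1\cdots h_i$ is the only normal word of length $i$ which is a proper initial segment of the normal form of an element of $P\cap g^{-1}\chi$. Hence it depends only on $(g,\chi)$, and does so in a Borel way.

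If $g\le g'\in\chi$, the infinite word for $g$ arises from the one for $g'$ by putting $g^{-1}g'$ in front and merging at most one pair of letters. As $\chi$ is directed, the sequences $(gh_1\cdots h_i)_i$ for any two choices of $g\in\chi$ have a common tail. We take for $g$ the first element of $\chi$ in a fixed enumeration of $G$, and apply Lemma~\ref{borel}(b).
\end{proof}

\begin{proposition}\label{transfer}
\begin{itemize}
\item[(i)] If the action of $\Gamma$ on $\Omega_\cK$ has weak containment, then so does the action of $G$ on $\Omega_P^G$, and $\lambda:C^*_s(P)\to C^*_r(P)$ is an isomorphism.
\item[(ii)] If $C^*_r(P)$ is exact, then so is $C_0(\Omega_\cK)\rtimes_r\Gamma$.
\item[(iii)] If the sets in $\cK$ have bounded cardinality, then $C^*_s(P)$ is nuclear.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma~\ref{embedding}, $C_0(\Omega_\cK)\rtimes_r\Gamma$ is a quotient of the subalgebra $C_0(\Omega_P^G)\rtimes_r\Gamma$ of $C_0(\Omega_P^G)\rtimes_rG$. Exactness passes to Morita equivalent algebras, to subalgebras and to quotients (see \cite{BO}). This proves (ii).

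For (i), by Lemmas~\ref{borel} and \ref{ends} it suffices to consider a representation $(\pi,u)$ on $\cH$ which is concentrated on $G\,j(\Omega^\infty_\cK)$. Let $\cH_0$ be the spectral subspace of $j(\Omega^\infty_\cK)$. By Lemma~\ref{embedding}, $\cH=\bigoplus_{g\Gamma\in G/\Gamma}u_g\cH_0$. So $(\pi,u)$ is induced from the representation of $C_0(\Omega_P^G)\rtimes\Gamma$ on $\cH_0$. The latter factors through $C_0(\Omega_\cK)\rtimes\Gamma=C_0(\Omega_\cK)\rtimes_r\Gamma$, hence through $C_0(\Omega_P^G)\rtimes_r\Gamma$. Induction from $\Gamma$ to $G$ preserves weak containment of representations and takes regular representations to regular representations. Thus $(\pi,u)$ is tempered. The statement about $\lambda$ follows from \S~\ref{setting}.

In case (iii), $\Omega_\cK^\infty$ is empty, so $\Omega_P^G$ is Borel amenable by Lemma~\ref{ends}. For second countable \'etale groupoids, Borel amenability implies topological amenability \cite{Re}. So $C^*_s(P)$ is nuclear by \S~\ref{setting}.
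\end{proof}

\section{Nuclearity}\label{nuc}

We can now answer Li's question.

\begin{theorem}\label{main}
There is a quasi-lattice ordered group $(G,P)$, with $G$ finitely generated, which has the following properties.
\begin{itemize}
\item[(i)] The left regular representation $\lambda:C^*_s(P)\to C^*_r(P)$ is an isomorphism.
\item[(ii)] $C^*_s(P)$ is simple and purely infinite.
\item[(iii)] $C^*_s(P)$ is not exact. In particular, it is not nuclear.
\end{itemize}
\end{theorem}

\begin{proof}
Take $\Gamma$ and $\cK$ from Theorem~\ref{thm-action}, and let $P=P(\cK)\subseteq G$. Lemma~\ref{qlo} and Proposition~\ref{transfer} give everything except (ii).

Because of (i), we may apply \cite[Theorem~3.7]{LR}. It says that a representation $\pi$ of $C^*_s(P)$ is faithful provided that $\prod_{k=1}^n\pi(1-v_{p_k}v_{p_k}^*)\ne0$ for all $p_1,\dots,p_n\in P\setminus\{e\}$, where the $v_p$ are the canonical isometries. Let $[\sigma_k,\tau_k]$ be the first letter of $p_k$. Choose a positive letter $q=[\sigma,\tau]$ with $|\sigma|>|\sigma_k|$ for all $k$. By \eqref{prefix}, $qP\cap p_kP=\emptyset$ for all $k$. So the product dominates $\pi(v_qv_q^*)$, which is non-zero if $\pi$ is non-zero. Hence $C^*_s(P)$ is simple. By \cite{La}, the reduced C*-algebra of a quasi-lattice ordered group is purely infinite whenever it is simple.
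\end{proof}

\begin{corollary}\label{action}
There is a minimal, non-amenable action of a finitely generated group $G$ on a second countable, totally disconnected, locally compact space $X$ such that $C_0(X)\rtimes G=C_0(X)\rtimes_rG$.
\end{corollary}

\begin{proof}
Take $X=\Omega_P^G$ for the pair $(G,P)$ above. The action has weak containment by Proposition~\ref{transfer}(i). Its crossed product is Morita equivalent to $C^*_s(P)$, hence simple and not nuclear. So the action is minimal and not amenable.
\end{proof}

Minimal groupoids are trivially inner exact. So weak containment does not imply amenability for inner exact \'etale groupoids either; see \cite{AD} for a survey of this problem.

Proposition~\ref{transfer} also shows that nuclearity of $C^*_s(P)$ does not force $P$ into an exact group.

\begin{theorem}\label{ambient}
For every torsion-free group $\Gamma$, there is a quasi-lattice ordered group $(G,P)$ such that $C^*_s(P)$ is nuclear and every group containing $P$ contains a copy of $\Gamma$. In particular, $P$ can be chosen so that it embeds into no exact group.
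\end{theorem}

\begin{proof}
Let $\cK$ consist of all non-empty subsets of $\Gamma$ with at most three elements. This complex is free because $\Gamma$ is torsion-free. Put $P=P(\cK)$. Then $C^*_s(P)$ is nuclear by Proposition~\ref{transfer}(iii).

Let $\iota$ be an embedding of $P$ into a group. For $g,h\in\Gamma$, choose $\rho\in\cK$ containing $g$ and $h$, and set
\[
\psi(g,h)=\iota([\{g\},\rho])\,\iota([\{h\},\rho])^{-1}.
\]
Comparison with the choice $\rho=\{g,h\}$ shows that this does not depend on $\rho$. Taking $\rho=\{g,h,k\}$, we get $\psi(g,h)\psi(h,k)=\psi(g,k)$. Also, $\psi$ is invariant under simultaneous left translation. Hence $g\mapsto\psi(e,g)$ is a homomorphism. If $\psi(e,g)=e$, then $t_{\{e\}}=t_{\{g\}}$ because $\iota$ is injective, so $g=e$.

For the last statement, take for $\Gamma$ one of the non-exact graphical small cancellation groups of \cite{Os}, which are torsion-free by \cite[Theorem~2.18]{Gru}. Exactness passes to subgroups.
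\end{proof}

\section{Open questions and future research}\label{future}

The group $G$ in Theorem~\ref{main} is finitely generated, but the semigroup $P$ is not. We do not know whether a finitely generated quasi-lattice ordered semigroup can be amenable in Nica's sense without having a nuclear C*-algebra. By \cite{BFS}, such a semigroup could not embed into an exact group.

The space in Corollary~\ref{action} is not compact. Restricting to a compact open subset gives a partial action on a compact space with the same properties, but we have not obtained a global one. A non-exact group has no amenable action on a non-empty compact space. So the remaining question is whether such a group can act on a non-empty compact space with weak containment. By \cite{DT} and \cite{FLZ}, its Stone--\v{C}ech compactification is never an example.

\end{document}
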